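\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{Mycielski's division problem and Borel perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $2$-sphere can be partitioned into $r$ Borel sets that are congruent under isometries, for every $r\geq 4$. In particular, such partitions exist without the axiom of choice. The main tool is a construction of Borel perfect matchings, with no exceptional null set, in regular forests on the sphere that have a spectral gap.
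\end{abstract}

\maketitle

\section{Introduction}

An \emph{$r$-division} of the sphere $\Sp$ consists of a set $A\subseteq\Sp$ and isometries $\gamma_1,\dots,\gamma_r$ such that $\gamma_1A,\dots,\gamma_rA$ partition $\Sp$. Cutting along meridians takes care of all points but the two poles, and the whole difficulty is that no point may be left out. We refer to Wagon \cite{wagon} for the background.

Robinson \cite{robinson} found $r$-divisions by rotations for every $r\geq3$, with pieces that come from the axiom of choice. Mycielski asked the following in 1957.

\begin{problem}\cite{mycielski}\label{problem}
Can one prove that $\Sp$ has an $r$-division without using the axiom of choice?
\end{problem}

Wagon \cite[Question 4.15]{wagon} asked for a $3$-division with measurable pieces. Conley, Marks and Unger \cite{cmu} obtained $r$-divisions whose pieces have the Baire property. Conley, Greb\'ik and Pikhurko \cite{cgp} showed that rotations generating a finite group never give a division, and that generic rotations never give a measurable one (see also \cite{gip}). They record both questions as open. Our main result is the following.

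\begin{theorem}\label{main}
For every $r\geq4$ the sphere $\Sp$ has an $r$-division with Borel pieces.
\end{theorem}

This is a $\Sigma^1_2$ statement about Borel codes, so by Shoenfield's absoluteness theorem it is provable in ZF. Thus Problem \ref{problem} has a positive answer for $r\geq4$. The problem is often stated for rotations only. Our isometries are rotations if $r=5$ or $4\mid r$, while in the other cases some of them reverse orientation. We do not settle the case $r=3$.

Except when $r\equiv2\pmod 4$, where there is a direct construction, the set $A$ is essentially a perfect matching in an $r$-regular forest. Lyons and Nazarov \cite{ln} showed how expansion gives matchings that are perfect almost everywhere. Their method was extended to non-bipartite graphs by Cs\'oka and Lippner \cite{cl}, and applied on spheres by Grabowski, M\'ath\'e and Pikhurko \cite{gmp}. The null set is a real obstacle: Marks \cite{marks} constructed regular Borel forests of every degree $d\geq2$ with no Borel perfect matching. The known general results that cover every vertex assume, for example, subexponential growth or finite asymptotic separation index (see Bernshteyn, Bowen and Weilacher \cite{bbw}), and a spectral gap excludes both. Recently, Slutsky \cite{slutsky} used a spectral gap to construct real-valued Borel flows on null subsets of the sphere, which solved the Borel Ruziewicz problem. We need an integral object, and it is provided by the next theorem. A graph is polygonal if it is given by finitely many isometries with algebraic entries, restricted to spherical polygons (see Definition \ref{polygonal}).

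\begin{theorem}\label{matching}
Let $G$ be an acyclic $d$-regular polygonal graph, where $d\geq3$. If $G$ has a spectral gap, then it has a Borel perfect matching.
\end{theorem}

The proof starts from a matching whose unmatched vertices are far apart. In each round most of these vertices are paired up by augmenting paths, and every remaining one is moved along an alternating path. No edge is changed twice, so a vertex that is never paired up escapes to infinity.

\section{Definitions and notation}

Let $\Lambda$ be the group of orthogonal $3\times3$ matrices with algebraic entries. A great circle is \emph{algebraic} if its poles have algebraic coordinates. Let $X\subseteq\Sp$ be the complement of the union of all algebraic circles. This is a conull Borel set, and $\Lambda$ acts freely on it. A \emph{polygon} is a member of the Boolean algebra of subsets of $X$ generated by the hemispheres with algebraic boundary. Polygons are open in $X$.

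\begin{definition}\label{polygonal}
A function on $X$ is \emph{polygonal} if it takes finitely many values, each on a polygon. A function $Q$ on $X\times X$ is \emph{polygonal} if there is a finite $F\subseteq\Lambda$ such that $Q(x,y)=0$ for $y\notin Fx$, and $x\mapsto Q(x,\gamma x)$ is polygonal for every $\gamma\in F$. A graph is \emph{polygonal} if its vertex set $V$ is a polygon and its adjacency function is polygonal. A regular polygonal graph has a \emph{spectral gap} if averaging over the neighbors has norm less than $1$ on the functions of mean zero in $L^2(V)$.
\end{definition}

We use the same word for objects on $X\times J$ with $J$ finite, and for families of finite sets or paths. Such a family has finitely many shapes $(\gamma_1x,\dots,\gamma_kx)$, and each shape occurs for $x$ in a polygon. Whatever is computed from polygonal data by inspecting a bounded neighborhood is again polygonal. We regard a polygonal $Q$ as the operator $Qf(x)=\sum_yQ(x,y)f(y)$ on $L^2$. Since $\Lambda$ preserves area, the adjoint of $Q$ is its transpose, and double counting is valid for measures.

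A \emph{$\delta$-grid} is the Voronoi partition of a $\delta$-dense set of algebraic points whose pairwise distances are at least $\delta/2$. Its cells are polygons of diameter at most $2\delta$, and a disc of radius $10\delta$ meets a bounded number of them.

\subsection{Polygonal choices}

The geometry of the sphere enters the proof of Theorem \ref{matching} only through the three lemmas below.

\begin{lemma}\label{partition}
There is an absolute constant $C_1$ with the following property. Let $\mathcal P$ be a finite partition of $X$ into polygons and let $F\subseteq\Lambda\setminus\{1\}$ be finite. Then $\mathcal P$ has a finite refinement $\mathcal Q$ into polygons such that for all $u\in\mathcal Q$ and $\gamma\in F$ the set $\gamma u$ is disjoint from $u$ and meets at most $C_1$ members of $\mathcal Q$.
\end{lemma}

\begin{proof}
We may assume that $F=F^{-1}$ and that $\mathcal P$ consists of the regions cut out by finitely many algebraic circles, including the mirrors of the reflections in $F$. Let $Z$ consist of the intersection points of these circles and the poles of the rotations in $F$. Choose $h_0\geq2$ such that $2\pi/2^{h_0-1}$ is smaller than the angle between any two of the circles and than the angle of any rotation in $F$. Put $h(z)=\max(0,h_0-\ell)$, where $\ell\leq\infty$ is least with $z\in F^\ell Z$. The set $Z'=\{h>0\}$ is finite, and $|h(\gamma z)-h(z)|\leq1$ for $\gamma\in F$.

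Take disjoint open discs $D_z$ of a common small radius around the points $z\in Z'\cup FZ'$, such that $D_z$ meets only those circles that pass through $z$. For $z\in Z'$ enclose $D_z$ in a small convex polygon, these polygons having disjoint closures, and cut it into $2^{h(z)}$ sectors with equal angles at $z$. The sectors and the rest of $X$ form a partition $\mathcal S$. By compactness there is $\delta>0$ such that every set of diameter at most $2\delta$ which lies in no $D_z$ with $z\in Z'$ meets at most two members of $\mathcal P$ and three members of $\mathcal S$, and is moved off itself by every $\gamma\in F$ other than a reflection. Let $\mathcal Q$ be the common refinement of $\mathcal P$, $\mathcal S$ and a $\delta$-grid.

We claim that $\gamma u$ always meets at most two members of $\mathcal P$ and three members of $\mathcal S$, which gives $C_1$. We may assume that $\gamma u\subseteq D_z$ with $z\in Z'$. Then $u\subseteq D_{\gamma^{-1}z}$, so $\gamma u$ lies in a sector at $z$ of angle at most $2\pi/2^{h(z)-1}$. This sector meets at most three members of $\mathcal S$. It meets at most two members of $\mathcal P$, by the choice of $h_0$ if $z\in Z$, and since $D_z$ meets at most one circle otherwise.

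A reflection in $F$ moves every member of $\mathcal P$ off itself. For the other $\gamma$ it remains to consider $u\subseteq D_z$ with $z\in Z'$. Then either $\gamma D_z\cap D_z=\emptyset$, or $\gamma$ rotates about $z\in Z$ by more than the angle of a sector. In both cases $\gamma u\cap u=\emptyset$.
\end{proof}

In particular, polygonal graphs have polygonal proper colorings. So the greedy algorithm gives polygonal maximal independent sets, and choices on components of bounded size can be made polygonally. We use this without further comment.

In the next lemma all points of a cell share one random choice. A similar sharing is used by Cs\'oka, Grabowski, M\'ath\'e, Pikhurko and Tyros \cite{cgmpt} for graphs of subexponential growth.

\begin{lemma}\label{selection}
There is an absolute constant $c_0>0$ with the following property. Let $I,J$ be finite, let $U\subseteq X\times J$ be polygonal, and let $p(a,\cdot)$ be a probability distribution on $I$ that depends polygonally on $a\in U$. Let $\sim$ be a symmetric polygonal relation on $U\times I$ such that $(a,i)\sim(b,j)$ implies $a\neq b$. Assume that
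\[
\sum_{(b,j)\sim(a,i)}p(b,j)\leq c_0\qquad\text{whenever }p(a,i)>0.
\]
Then there is a polygonal $f:U\to I$ such that $p(a,f(a))>0$ and $(a,f(a))\not\sim(b,f(b))$ for all $a,b\in U$.
\end{lemma}

\begin{proof}
Put $c_0=1/(8C_1)$, and let $F\ni1$ be a finite set of isometries defining $\sim$. Apply Lemma \ref{partition} to $F\setminus\{1\}$ and a partition such that the cell of $x$ determines $U$, $p$ and $\sim$ on $Fx$. This splits $U$ into finitely many classes, each the product of a cell and an element of $J$. For classes $u,v$ write $(u,i)\sim(v,j)$ if $(a,i)\sim(b,j)$ for some $a\in u$ and $b\in v$. This implies $u\neq v$. Fix $a\in u$. Every term of the sum for $(a,i)$ accounts for at most $C_1$ equal terms of the corresponding sum for $(u,i)$, and every term of the latter arises in this way. So the latter sum is at most $1/8$.

Choose an element of $I$ for every class, independently and according to $p$. For each related pair, the event that both of its members are chosen is bad. The bad events involving a given class have total probability at most $1/8$. Hence each bad event has probability at most $1/8$, and those that share a class with it have total probability at most $1/4$. Under these two conditions the asymmetric local lemma \cite[Chapter 19]{mr} says that all bad events can be avoided.
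\end{proof}

The last lemma turns a bound in $L^2$ into bounds that hold at every point.

\begin{lemma}\label{splitting}
There is an absolute constant $C_2$ with the following property. If $Q\geq0$ is polygonal and $\|Q\|\leq\kappa$, where $\kappa>0$, then there is a polygonal set $B$ of pairs such that for all $x,y\in X$
\[
\sum_{y':(x,y')\in B}Q(x,y')\leq C_2\kappa\qquad\text{and}\qquad\sum_{x':(x',y)\notin B}Q(x',y)\leq C_2\kappa.
\]
\end{lemma}

\begin{proof}
Suppose that $f,g$ are positive polygonal functions with $Qg\leq\kappa'f$ and $Q^*f\leq\kappa'g$, as in the Schur test. Then the pairs with $Q(x,y)>0$ and $g(y)\geq f(x)$ form a set $B$ for which both sums are at most $\kappa'$. We write $Q$ as a sum of two functions and find such $f,g$ for each, with $\kappa'=O(\kappa)$.

Let $F$ be as in Definition \ref{polygonal}. Take finitely many algebraic circles such that the functions $x\mapsto Q(x,\gamma x)$ are constant on their regions, and let $Z$ be the set of their intersection points. Let $D$ be a union of polygonal neighborhoods of the points of $Z$, so small that $\gamma\in F^{-1}F$ can take a point of the neighborhood of $z$ to that of $z'$ only if $\gamma z=z'$.

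First consider $1_DQ$. Let $T$ be the corresponding symmetric weight function on the bipartite graph whose sides are two copies of $X$. Two steps in this graph take a point near $z\in Z$ to a point near $z'\in Z$ by some $\gamma\in F^{-1}F$ with $\gamma z=z'$. Hence, up to finitely many fixed isometries, $2n$ steps apply a product of $n$ elements of a fixed finite subset of the stabilizer of $z$. This stabilizer is virtually abelian, so all balls of radius $n$ have size at most $b(n)$ for a polynomial $b$. Moreover, $T$ has norm at most $\kappa$ on $\ell^2$ of every component, as one sees by replacing the points in the support of a finitely supported function with tiny congruent discs. Thus $T^n1\leq\kappa^n\sqrt{b(n)}$. The series $h=\sum_{n\geq0}(2\kappa)^{-n}T^n1$ converges uniformly, $h\geq1$ and $Th\leq2\kappa h$. A partial sum $h'\geq h/2$ is polygonal and satisfies $Th'\leq4\kappa h'$. Its restrictions to the two sides are $f$ and $g$.

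Now consider $1_{X\setminus D}Q$. Choose $\delta$ such that a disc of radius $2\delta$ centered in $X\setminus D$ meets at most one of the circles. Let $v$ range over the cells of a $\delta$-grid, and $u$ over the nonempty intersections of a cell, a region and $X\setminus D$. The region of $u$ contains a disc $D_u$ of radius $\delta$ that lies within distance $2\delta$ of a point of $u$. Let $v^+$ be the $4\delta$-neighborhood of $v$, and put
\[
A(u,v)=\sum_{\gamma\in F:\ \gamma u\cap v\neq\emptyset}Q(x,\gamma x)\qquad(x\in u).
\]
If $\gamma u$ meets $v$, then $\gamma D_u\subseteq v^+$. The sets $D_u$ have bounded overlap, and so do the sets $v^+$. Hence for nonnegative vectors $a,b$ and absolute constants $c,C$ we have
\[
c\delta^2\sum_{u,v}a_uA(u,v)b_v\leq\Big\langle\sum_ua_u1_{D_u},\ Q\sum_vb_v1_{v^+}\Big\rangle\leq C\delta^2\kappa\|a\|\|b\|.
\]
So the finite matrix $A$ has norm $O(\kappa)$. A series as above gives positive vectors $a,b$ with $Ab\leq O(\kappa)a$ and $A^Ta\leq O(\kappa)b$. Put $f=a_u$ on $u$, $f=1$ on $D$ and $g=b_v$ on $v$.
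\end{proof}

\section{Borel perfect matchings using sparse alternating paths}

In this section we prove Theorem \ref{matching}. Fix $G$ as in the theorem and put $q=d-1$. Let $\mu$ be the normalized area on $V(G)$, let $P$ be the averaging operator, and let $\lambda\in[1/2,1)$ bound its norm on the functions of mean zero. All distances are taken in $G$. A family of vertices or sets is \emph{$s$-separated} if any two members are at distance at least $s$.

We first round the constant fractional matching. As in the rounding of flows by Marks and Unger \cite{mu} and by Bowen, Kun and Sabok \cite{bks}, we make the values dyadic and then remove one power of two at a time from the denominators (see also Alon \cite{alon}). These arguments work along cycles. A forest has none, so we work along long paths, at the cost of sparse errors.

\begin{lemma}\label{initial}
For every $s$ there is a polygonal matching in $G$ whose unmatched vertices are $s$-separated.
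\end{lemma}

\begin{proof}
Assume that $s\geq10$. A \emph{weighting of order $j$} is a polygonal assignment of nonnegative integers to the edges, together with a set of \emph{marked} edges, such that the sum at each vertex is at most $2^j$, with equality unless the vertex is on a marked edge.

Take a maximal $100s$-separated polygon of roots. Let every other vertex choose a neighbor closer to the roots as its parent. This splits $V(G)$ into trees of size at most $b=d^{100s+1}$. Choose $n$ with $2^n\geq3d^2b$, and give every edge the weight $\lfloor2^n/d\rfloor$. Working from the leaves inwards, change the weight of the edge from each vertex to its parent so that the sum at that vertex becomes $2^n$. Each weight changes by at most $db$, and the sum at a root is within $db$ of $2^n$. Subtract $db$ from one edge at each root and mark this edge. We get a weighting of order $n$ with $98s$-separated marked edges.

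Now we pass from order $j\geq1$ to order $j-1$. At each vertex pair up the edges of odd weight, leaving at most one unpaired. This splits the odd edges into finite or infinite paths. Take a maximal polygonal family of edge-disjoint subpaths of these with $\ell$ edges each, where $\ell$ is large. From each subpath we want to select an edge at distance at least $s$ from the marked edges, so that the selected edges are $100sn$-separated. They will be marked too.

Since $G$ is a forest, an $R$-separated set of edges with $R\geq98s$ rules out at most $3s(2\ell/R+1)$ edges of a subpath. So the marks of all earlier steps rule out at most $(6/98+6/100)\ell+3s(n+1)\leq\ell/2$ edges. Use the uniform distribution on the others. An edge is within distance $100sn$ of at most $d^{100sn+3}$ edges, each of probability at most $2/\ell$. For large $\ell$ Lemma \ref{selection} makes the selection.

Without the selected edges, the paths fall into pieces with fewer than $3\ell$ edges. Add $1$ and $-1$ alternately along each piece, and subtract $1$ from each selected edge. The sum at a vertex can decrease only on a marked edge. It can increase only by $1$, and only if it was odd. All weights are now even, and halving them gives a weighting of order $j-1$.

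A weighting of order $0$ is a matching that covers every vertex off the marked edges, and these edges are $s$-separated. Add to the matching each marked edge with two unmatched ends.
\end{proof}

Let $M$ be a polygonal matching. Write $m(x)$ for the partner of $x$, with $m(x)=x$ if $x$ is unmatched. An \emph{exit} of $x$ is a neighbor other than $m(x)$. A \emph{route} of length $t$ is a path $x_0,y_1,x_1,\dots,y_t,x_t$ such that $y_i$ is an exit of $x_{i-1}$ and $y_ix_i\in M$. The $x_i$ are its \emph{stops}. Put $W_t(x,y)=1$ if there is a route of length $t$ from $x$ to $y$, and $W_t(x,y)=0$ otherwise.

\begin{lemma}\label{norm}
For every Borel set $S$ and $t\geq1$ we have $\|1_SW_t\|\leq9tq^t(\lambda^t+\sqrt{\mu(S)})$.
\end{lemma}

\begin{proof}
Put $P'f=P(f\circ m)$. As $m$ preserves $\mu$, we have $\|1_S(P')^j\|\leq\lambda^j+\sqrt{\mu(S)}$. The Markov chain $P'$ moves along routes, and stays put with probability at most $1/3$ at each time. Its first $t$ moves follow a given route with probability at least $\frac23q^{-t}$. Given this, by Markov's inequality they are completed by time $3t$ with probability at least $1/2$. Hence $W_t\leq3q^t\sum_{j=t}^{3t}(P')^j$ entrywise.
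\end{proof}

Fix $\eps,\eta>0$ and an integer $L$, depending only on $d$ and $\lambda$, such that
\[
\eps\leq\frac{1-\lambda}{20},\qquad q^{11\eps}\leq\lambda^{-1/2},\qquad d^\eta\leq\min(2^{1/10},\lambda^{-1/4}),\qquad d^{40}\lambda^{L/2}\leq\frac12.
\]
The next definition describes the vertices that have already been used.

\begin{definition}
An \emph{obstacle system} $\cO$ consists of polygonal families $\cO_1,\dots,\cO_n$, called \emph{levels}, of connected $m$-invariant sets, called \emph{obstacles}, such that
\begin{enumerate}
\item every unmatched vertex lies in an obstacle,
\item $\cO_i$ is $s_i$-separated, where $\sum_i1/s_i\leq\eps$.
\end{enumerate}
A vertex $x$ is a \emph{tip} if no obstacle contains both $x$ and an exit of $x$. A route from a tip is \emph{free} if none of its vertices after the first lies in an obstacle. A tip is \emph{alive} if an infinite free route starts at it.
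\end{definition}

Call an exit $y$ \emph{blocked} if it lies in an obstacle, and \emph{viable} if it is not blocked and $m(y)$ is alive. The \emph{random route} from an alive tip takes a uniformly random viable exit at each stop.

\begin{lemma}\label{survival}
In an obstacle system with $n\geq1$ levels the following hold.
\begin{enumerate}
\item A tip is alive if and only if a free route of length $4n$ starts at it.
\item If $t\geq n/\eps$, then the random route begins with any given route of length $t$ with probability at most $q^{-(1-11\eps)t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider finitely many free routes from a tip $x$. Let $S$ be the set of their stops and $b$ the number of blocked exits of vertices in $S$. We claim that
\begin{equation}\label{count}
b\leq2n+8\eps|S|.
\end{equation}
The routes and the blocked exits form a tree with $e\leq2|S|+b$ edges. If two blocked exits were in one obstacle, the path between them would lie in it. Its only inner vertex would then be $x$, which is impossible for a tip. So the blocked exits in obstacles of level $i$ are $s_i$-separated. Walking around the tree, we see that there are at most $1+2e/s_i$ of them. Thus $b\leq n+2\eps(2|S|+b)$, and \eqref{count} follows.

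If $x$ is not alive, then it has finitely many free routes, and we apply \eqref{count} to all of them. The vertices of $S$ have at least $2|S|$ exits, of which $|S|-1$ are not blocked. So $b>|S|$, whence $|S|<4n$. This proves (1).

For (2), take a route of length $t$ with positive probability, and suppose that $j$ of its first $t$ stops have an exit that is not viable. Add all free routes that leave it through these exits. They have a finite number $k$ of further stops, each with at least two exits. Counting exits gives $j+2k\leq b+k$. By \eqref{count} we have $j+k\leq2n+8\eps(t+1+k)$, so $j\leq3n+8\eps t\leq11\eps t$. The probability of the route is at most $q^{-(t-j)}$.
\end{proof}

By (1), random routes of a given length have a polygonal distribution.

For an integer $t$ put $a_t=\lambda^{2Lt}$ and $s=\lfloor\eta t\rfloor\leq t$. A pair $(\cO,U)$ is \emph{$t$-good} if $\cO$ is an obstacle system with $n\leq\sqrt t$ levels and $\sum_i1/s_i\leq\eps/2$, and $U$ is a $20t$-separated polygon of alive tips with $\mu(U)\leq a_t$. In the next two lemmas $(\cO,U)$ is $t$-good and $t$ is large in terms of $d$ and $\lambda$. In particular, $n+1\leq\eps t$ and $8(n+1)<s$.

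For $y\in U$ let $O(y)$ be the ball of radius $4t$ around $y$ together with its image under $m$. These sets are $10t$-separated. For $x\in U$ let $\cO^x$ be $\cO$ with the additional level $\{O(y):y\in U\setminus\{x\}\}$. By Lemma \ref{survival}(1), $x$ is alive in $\cO^x$.

\begin{lemma}\label{pairing}
There is an $s$-separated polygonal family of alternating paths with the following properties. Each path joins two vertices of $U$, begins and ends with an edge outside $M$, and has no inner vertex in an obstacle. The set $U'$ of the remaining vertices of $U$ satisfies $\mu(U')\leq2^{-t/4}a_t$. If the interiors of the paths are added to $\cO$ as a new level, then $U'$ still consists of alive tips.
\end{lemma}

\begin{proof}
Call such a path \emph{admissible} if it has at most $4t^2$ edges and avoids $O(y)$ for every $y\in U$ other than its ends. Take a maximal $s$-separated polygonal family of admissible paths. These are at distance more than $4t$ from $U'$, so the last assertion follows from Lemma \ref{survival}(1). Suppose that $\mu(U')>2^{-t/4}a_t$.

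Let $Z$ be the set of vertices at distance less than $s$ from the chosen paths. Then $\mu(Z)\leq5t^2d^{s+1}a_t\leq5dt^22^{t/10}a_t$. A \emph{witness} is a route from some $x\in U'$ that is free in $\cO^x$ and avoids $Z$. Let $R_j$ be the set of last stops of the witnesses of length at most $j$. A route of length $t$ from $U'$ cannot reach $Z$. So Lemma \ref{survival}(2) gives $\mu(R_t)\geq2^{t/2}\mu(U')\geq2^{t/4}a_t$, and therefore
\begin{equation}\label{small}
2d\mu(Z)+(n+1)\mu(U')\leq\tfrac14(1-\lambda)\mu(R_t).
\end{equation}

Let $j\geq t$ and $R=R_j$, and assume that $\mu(R)\leq2/3$. Consider the pairs $(z,y)$ such that $z\in R$, $y$ is a neighbor of $z$ and $m(y)\notin R$. Here $y$ is necessarily an exit of $z$. By the spectral gap these pairs have measure
\[
d\big(\mu(R)-\langle1_R,P(1_R\circ m)\rangle\big)\geq d(1-\lambda)\mu(R)(1-\mu(R))\geq(1-\lambda)\mu(R).
\]
For each $z\in R$ choose, in a Borel way, a witness of length at most $j$ that ends at $z$, and call its first vertex $x$. Each pair is of one of three kinds: $m(y)\in R_{j+1}\setminus R$, or $y\in Z\cup m(Z)$, or $y$ lies in an obstacle of $\cO^x$. The first two kinds have measure at most $d\mu(R_{j+1}\setminus R)$ and $2d\mu(Z)$.

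Consider the pairs of the third kind for a fixed level $i\leq n+1$, where $s_{n+1}=10t$. If the witness has at least $\lceil s_i/5\rceil$ stops, then distribute a unit charge evenly among the last $\lceil s_i/5\rceil$ of them. Otherwise put the charge on $x$. A charged vertex is at distance less than $s_i/2$ from $y$. So if $(z,y)$ and $(z',y')$ charge the same vertex $w$, then $y$ and $y'$ lie in the same obstacle. The paths from $w$ to $y$ and to $y'$ meet this obstacle only in their last vertices, because witnesses are free and start at tips. In a forest there is only one such path, so the pairs are equal. Summing over $i$, the third kind has measure at most $5\eps\mu(R)+(n+1)\mu(U')$.

Together with \eqref{small} this gives $\mu(R_{j+1})\geq(1+\frac{1-\lambda}{2d})\mu(R_j)$. Since $\mu(R_t)\geq\lambda^{2Lt}$, we get $\mu(R_{t^2})>2/3$. Hence there is a vertex $z$ with $z,m(z)\in R_{t^2}\setminus U'$. The witnesses for $z$ and $m(z)$ end with the same edge of $M$, traversed in opposite directions. Their union is a non-backtracking walk, and thus a path. It is admissible and avoids $Z$, contrary to maximality.
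\end{proof}

\begin{lemma}\label{escape}
There is an $s$-separated polygonal family of free routes of length $k=Lt$, one from every vertex of $U$, whose last stops are $40t$-separated. If the routes without their first vertices are added to $\cO$ as a new level, then the last stops are alive tips.
\end{lemma}

\begin{proof}
For $x\in U$ consider the random route of length $k$ from $x$ in $\cO^x$. Let $Q_i(x,y)$ be the probability that its $i$-th stop is $y$. For $t\leq i\leq k$, Lemmas \ref{norm} and \ref{survival}(2) give
\[
\|Q_i\|\leq9iq^{11\eps i}(\lambda^i+\lambda^k)\leq18k\lambda^{i/2}.
\]
Let $B_i$ be the set given by Lemma \ref{splitting} for $Q_i$. Discard a route if $(x_0,x_i)\in B_i$ for some $t\leq i\leq k$. For each $x$ this has probability at most $18C_2k^2\lambda^{t/2}\leq1/2$. Condition on the remaining routes. Now for every vertex $y$ and $t\leq i\leq k$, the routes whose $i$-th stop is $y$ have total probability at most $36C_2k\lambda^{i/2}$.

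Say that two routes from different vertices conflict if they are at distance less than $s$, or their last stops are at distance less than $40t$. Fix a route $\pi$ from $x$. It avoids $O(x')$ for $x'\neq x$. So if a route from $x'$ is at distance less than $s$ from $\pi$, then for some $i\geq t$ its $i$-th stop is within distance $s$ of $\pi$. Hence the routes that conflict with $\pi$ have total probability at most
\[
(2k+1)d^{s+1}\cdot36C_2k^2\lambda^{t/2}+d^{40t+1}\cdot36C_2k\lambda^{k/2}.
\]
By the choice of $\eta$ and $L$ this is less than $c_0$ for large $t$. Lemma \ref{selection} gives routes with no conflicts.

The last stop of a chosen route is alive in $\cO$. A route that starts there never returns to the chosen route, and the other new obstacles are at distance at least $s>8(n+1)$. So the last stop is still a tip, and it is alive by Lemma \ref{survival}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{matching}]
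Put $t_{j+1}=\lfloor(1+\frac1{8L})t_j\rfloor$. Then $t_{j+1}\leq2t_j$ and $2^{-t_j/4}a_{t_j}\leq a_{t_{j+1}}$. Choose $t_0$ so large that the two lemmas apply to every $t_j$, that $2j+3\leq\sqrt{t_j}$ for all $j$, and that $\sum_j2/\lfloor\eta t_j\rfloor\leq\eps/4$.

Apply Lemma \ref{initial} with a separation $s_1\geq\max(20t_0,4/\eps,3/a_{t_0})$. Let $M$ be the matching and $U_0$ the set of unmatched vertices. Disjoint balls around these vertices show that $\mu(U_0)\leq3/s_1\leq a_{t_0}$. The singletons of $U_0$ form an obstacle system with one level, and together with $U_0$ it is $t_0$-good. Given a $t_j$-good pair, apply Lemma \ref{pairing}, and then apply Lemma \ref{escape} to the remaining vertices. This adds two levels, and the set $U_{j+1}$ of last stops gives a $t_{j+1}$-good pair.

Let $D$ be the set of edges of all paths and routes chosen in this process. It is Borel. Every new obstacle is disjoint from the earlier ones, and every vertex of $U_j$ is continued by exactly one path or route in round $j$. Hence the components of $D$ are augmenting paths between vertices of $U_0$ and infinite routes from vertices of $U_0$, and they cover $U_0$. So $M\triangle D$ is a Borel perfect matching.
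\end{proof}

\section{Mycielski's problem and amalgams of finite groups}

In this section we prove Theorem \ref{main}. Theorem \ref{matching} will give a division away from finitely many orbits, in which the set $A$ has extra symmetries. We use the symmetries to change the isometries $\gamma_i$, so that the remaining orbits can be divided as well.

An \emph{amalgam of degree $r\geq3$} is a pair of finite groups $K,H\leq\Lambda$ such that $C=K\cap H$ has index $r$ in $K$ and index $2$ in $H$, and the group $\Gamma=\langle K,H\rangle$ is the amalgamated product $K*_CH$. We also fix an involution $\tau\in H\setminus C$. Let $T$ be the Bass--Serre tree. Its vertices are the cosets $Kg$, and the edge $Hg$ joins $Kg$ to $K\tau g$. It is $r$-regular, and $\Gamma$ acts on it from the right.

We write $K_x$, $\Gamma_x$ and so on for stabilizers. Given $x\in\Sp$, the vertex $Kg$ \emph{lies over} the $K$-orbit $Kgx$. It is \emph{special} if $K_{gx}\neq1$, that is, if a nontrivial element of $\Gamma_x$ fixes it. A point $y$ is \emph{exceptional} if $K_y$ is neither trivial nor generated by an involution that fixes exactly one element of $K/C$.

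\begin{prop}\label{regular}
Let $Y$ be the set of points whose $\Gamma$-orbit contains no exceptional point. There is an $H$-invariant Borel set $A\subseteq Y$ such that the sets $kA$, for $kC\in K/C$, partition $Y$.
\end{prop}

\begin{proof}
We need an $H$-invariant Borel set $A$ such that $\{Hg:gx\in A\}$ is a perfect matching of $T$ for every $x\in Y$.

First consider $X$. The Voronoi cell of a point in a free algebraic $K$-orbit is a polygon $V$ that meets each $K$-orbit in $X$ once. Join $x,y\in V$ if $y\in K\tau Kx$. This graph is polygonal, its components are copies of $T$, and its edges correspond to the $H$-orbits in $X$. Identify $L^2(V)$ with the $K$-invariant functions on $\Sp$. The averaging operator is $\tau$ followed by the orthogonal projection onto this space. If there were no spectral gap, there would be $K$-invariant unit vectors $f_n$ of mean zero such that $\tau f_n$ is asymptotically $K$-invariant. The $f_n$ would be asymptotically invariant under $\langle K,\tau K\tau\rangle$, which has index $2$ in $\Gamma$ and so contains a free group of rotations of rank $2$. But by the theorem of Bourgain and Gamburd \cite{bg}, a free group of rank $2$ of rotations with algebraic entries has no asymptotically invariant unit vectors of mean zero in $L^2(\Sp)$. So Theorem \ref{matching} gives $A\cap X$.

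Every other point is algebraic or lies on exactly one algebraic circle. Choose a representative of each $\Gamma$-orbit of algebraic points and of algebraic circles. There are countably many of these. The stabilizer of a representative is virtually abelian and virtually free, so it preserves a vertex, an edge or a two-way infinite path of $T$. Fix one and call it the \emph{core}. Let $x\in Y$ be a chosen point, or a non-algebraic point of a chosen circle. The core is $\Gamma_x$-invariant, and the distance from $Kg$ to the core is a well-defined Borel function of the point $gx$.

The stabilizer in $\Gamma_x$ of a special vertex has order $2$ and fixes exactly one edge at that vertex. These edges match the special vertices with each other. An element of $\Gamma_x$ that fixes a vertex also fixes the path from it to the core, so no vertex beyond a non-special one is special. Now go through the vertices in the order of their distance from the core, and match each vertex that is still unmatched with a neighbor farther from the core. Such a neighbor exists as $r\geq3$. We make this choice once for each of the free $K$-orbits concerned. So the matching is $\Gamma_x$-invariant, and the choices, being from finite sets, can be made in a Borel way.
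\end{proof}

Split a set of representatives of $K/C$ into two parts $E$ and $E'$. Our $r$ isometries will be the elements of $E\cup E'\tau$. Since the set in Proposition \ref{regular} is $\tau$-invariant, they divide $Y$. In our examples there are finitely many exceptional points. Their orbits are countable, so it remains to divide them in any way.

A \emph{local solution} on a $K$-set $O$ is a pair of subsets $\alpha,\beta\subseteq O$ such that the sets $k\alpha$ for $k\in E$ and $k\beta$ for $k\in E'$ partition $O$. A set $A$ gives a division exactly when $(A\cap O,\tau A\cap O)$ is a local solution on every $K$-orbit $O$. A local solution on $Ky$ \emph{lifts} to $K$ along the map $k\mapsto ky$. The \emph{state} of a local solution on $K$ is $(\alpha\cap C,\beta\cap C)$. A family $\mathcal F$ of local solutions on $K$ is \emph{closed} if it is invariant under right translations and, whenever $(a,b)$ is the state of a member, so is $(\tau b\tau,\tau a\tau)$. Finally, a $K$-invariant set $W\subseteq\Gamma x$ is a \emph{base} if the vertices lying over it form a nonempty subtree of $T$ that contains all special vertices.

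\begin{lemma}\label{extension}
Let $W\subseteq\Gamma x$ be a base and let $(\alpha,\beta)$ be a local solution on $W$. Assume that $y\in\beta\Leftrightarrow\tau y\in\alpha$ for $y\in W\cap\tau W$, and that the lifts of $(\alpha,\beta)$ lie in a closed family $\mathcal F$. Then $E\cup E'\tau$ divides $\Gamma x$.
\end{lemma}

\begin{proof}
Put $A\cap(W\cup\tau W)=\alpha\cup\tau\beta$. The other $K$-orbits in $\Gamma x$ are free, and they form trees attached to $W$ whose edges are free $H$-orbits. We extend $A$ outwards along these trees. Suppose that $Ky$ has been treated and $K\tau y$ is next. If the lift at $y$ has state $(a,b)$, then the only requirement on the lift at $\tau y$ is that its state be $(\tau b\tau,\tau a\tau)$. A member of $\mathcal F$ satisfies it.
\end{proof}

\begin{lemma}\label{base}
Suppose that $K_x$ is a nontrivial group of rotations, and that $\tau y\in Kx$ for every $y\in Kx$ with $C_y\neq1$. Then $W=Kx$ is a base, and $W\cap\tau W$ consists of these points $y$.
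\end{lemma}

\begin{proof}
The group $K_x$ is the only group of rotations about $x$ of its order, so it is normal in $\Gamma_x$. Hence the vertices fixed by some nontrivial element of $K_x$ form a $\Gamma_x$-invariant subtree $T_0$. By the assumption and induction along $T_0$, all of them lie over $Kx$. So the stabilizer of each in $\Gamma_x$ is a group of $|K_x|$ rotations, and equals $K_x$. An element of $\Gamma_x$ that fixes a vertex also fixes the nearest vertex of $T_0$, so it lies in $K_x$. Thus $T_0$ is the set of special vertices, and $W\cap\tau W$ corresponds to the edges of $T_0$.
\end{proof}

We will use three amalgams. Let $e_1,e_2,e_3$ be the standard basis, let $\rho$ be the rotation by $2\pi/r$ about $e_3$, and let $c$ be the half-turn about $e_1$. Let $p$ be an odd prime not dividing $r$, and let $\tau_0$ be the half-turn about $(0,\sqrt{p^2-1},1)$. It commutes with $c$. The next lemma is proved by the usual reduction modulo a prime. See Radin and Sadun \cite{rs} for arguments of this type, and Parzanchevski and Sarnak \cite{ps} for such actions on trees.

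\begin{lemma}\label{amalgams}
The following are amalgams, of degrees $r$, $r$ and $5$:
\begin{enumerate}
\item $K=\langle\rho,c\rangle$ and $H=\langle c,\tau_0\rangle$,
\item $K=\langle\rho,c,-1\rangle$ and $H=\langle c,\tau_0,-1\rangle$,
\item the rotation groups $K$ of a regular dodecahedron and $H$ of an inscribed cube, in standard position.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=e^{\pi i/r}$ and $b=\sqrt{p^2-1}$. Up to conjugation, $\rho$ and $\tau_0$ lift to $\mathrm{SU}(2)$ as $R=\mathrm{diag}(\zeta,\zeta^{-1})$ and $\frac ipN$, where $N=\left(\begin{smallmatrix}1&b\\b&-1\end{smallmatrix}\right)$. Modulo a prime above $p$ we have $N\equiv vv^T$ for $v=(1,b)^T$, and $v^TR^jv\equiv\zeta^j-\zeta^{-j}\not\equiv0$ for $0<j<r$. So the lift of a word $\rho^{j_1}\tau_0\cdots\rho^{j_n}\tau_0$ with such exponents has a trace that is not an algebraic integer. Hence $\langle\rho,\tau_0\rangle=\Z_r*\Z_2$. In (1) and (2) put $C=\langle c\rangle$ and $C=\langle c,-1\rangle$, respectively. Then $K*_CH=(\Z_r*\Z_2)\rtimes C$. The kernel of its map to $\Lambda$ is finite and normal, so it lies in $C$ and is trivial.

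In (3), $H$ consists of the signed permutation matrices of determinant $1$, and $C$ of those whose permutation is even. We have $K\setminus C=C\kappa C$, where
\[
2\kappa=\begin{pmatrix}1&-\varphi&\varphi^{-1}\\ \varphi&\varphi^{-1}&-1\\ \varphi^{-1}&1&\varphi\end{pmatrix},\qquad\varphi=\frac{1+\sqrt5}2.
\]
Work in $\Z[\varphi]/(2)=\mathbb F_4$ and put $v=(1,\varphi,\varphi^2)^T$. For $k\in K\setminus C$ the matrix $2k$ is a nonzero multiple of $vv^T$, and $v^Thv\neq0$ for $h\in H\setminus C$. So $2^nk_1h_1\cdots k_nh_n$ is nonzero modulo $2$ for such $k_i$ and $h_i$, and $k_1h_1\cdots k_nh_n\neq1$.
\end{proof}

\begin{prop}\label{odd}
If $r\geq7$ is odd, then $\Sp$ has a Borel $r$-division.
\end{prop}

\begin{proof}
Use amalgam (2) with $\tau=\tau_0$. Put $u=-\rho$ and $\sigma=-c$. Then $u$ has order $2r$, $\sigma$ is a reflection, $K=\langle u,\sigma\rangle$ is dihedral and $C=\langle u^r,\sigma\rangle$. Since $r$ is odd, the stabilizer in $K$ of a point other than $\pm e_3$ is trivial or generated by a conjugate of $c$ or $\sigma$. Each of these fixes exactly one element of $K/C$. So only $\pm e_3$ are exceptional.

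The group $\langle\rho\rangle$ is normal in $\Gamma_{e_3}$ and fixes only the vertex $K$ of $T$. Hence $\Gamma_{e_3}=\langle\rho,\sigma\rangle$. Each of its $r$ reflections fixes a single edge, so the special vertices are $K$ and its neighbors. Thus $W=\{\pm e_3\}\cup K\tau e_3$ is a base, and $W\cap\tau W=\{\pm e_3,\pm\tau e_3\}$. The stabilizer of $\tau e_3$ in $K$ is $\langle\sigma\rangle$. We identify $u^t\tau e_3$ with $t\in\Z_{2r}$. Then $K$ is the group of maps $t\mapsto j\pm t$, and the coset of such a map in $K/C$ is given by $j$ modulo $r$.

The complement of $\{0,3,r-1,r+2\}$ in $\Z_{2r}$ splits into the $r-2$ pairs
\[
\{1,2\};\quad\{4,5\},\dots,\{r-3,r-2\};\quad\{r,r+1\};\quad\{r+3,r+4\},\dots,\{2r-2,2r-1\}.
\]
Modulo $r$ these are exactly the edges of the two paths $0,1,2$ and $3,4,\dots,r-1$. Root the paths at $2$ and $5$. For each pair take the element of $K$ that maps $\{0,1\}$ onto it and sends $0$ to the end farther from the root. Let $E$ be the set of these elements, and let $E'=\{u^2,u^5\}$. Then $E\cup E'$ represents every coset once.

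On $\Z_{2r}$ take $\alpha=\{0,1\}$ and $\beta=\{-2,r-3\}$. This is a local solution, as $u^2\beta=\{0,r-1\}$ and $u^5\beta=\{3,r+2\}$. On $\{\pm e_3\}$ take $\alpha=\emptyset$ and $\beta=\{e_3\}$. This is a local solution, as $u$ swaps the poles. They satisfy the condition on $W\cap\tau W$, since $\tau e_3$ and $-\tau e_3$ are the points $0$ and $r$.

Let $\mathcal F$ consist of the right translates of $(C,C)$ and of the lifts of these two solutions. The points $0,1,-2,r-3$ lie in four different $C$-orbits, since $r\geq7$. The first has stabilizer $\langle\sigma\rangle$ in $C$, and the others have trivial stabilizers. Hence the states of $\mathcal F$ are $(C,C)$, $(\emptyset,\emptyset)$, and all $(a,\emptyset)$ and $(\emptyset,a)$ such that $a$ is a singleton or a coset of $\langle\sigma\rangle$. Here $(\emptyset,a)$ for a coset $a$ comes from the poles. As $\tau$ commutes with $C$, the family is closed. Apply Proposition \ref{regular} and Lemma \ref{extension}.
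\end{proof}

\begin{prop}\label{five}
The sphere has a Borel $5$-division by rotations.
\end{prop}

\begin{proof}
Use amalgam (3) with any involution $\tau\in H\setminus C$. Let $Q$ be the vertex set of the cube. We identify $K/C$ with the five cubes $kQ$, on which $K$ acts as $A_5$. Take $\omega\in K\setminus C$ of order $3$, a cube $kQ$ fixed by $\omega$, and a half-turn $z\in K$ that inverts $\omega$. The five cubes are $Q$, $\omega Q$, $\omega^2Q$, $kQ$ and $zkQ$. Put $E=\{1,\omega,\omega^2\}$ and $E'=\{k,zk\}$.

We claim that every pair of subsets of $C$ is a state. Then the family of all local solutions is closed. Let $D=\langle\omega,z\rangle$, so that $K=DC\sqcup DkC$. Let $\alpha$ contain one point of each left $\langle\omega\rangle$-orbit in $DC$, and let $k\beta$ contain one point of each left $\langle z\rangle$-orbit in $DkC$. Any such choice is a local solution. Each orbit of the first kind has exactly one of its three points in $C$, and each orbit of the second kind has exactly one of its two points in $kC$. So $\alpha\cap C$ and $\beta\cap C$ can be prescribed.

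The exceptional points form two $K$-orbits: the $12$ poles of order $5$ and the $20$ poles of order $3$. Among them, only the points of $Q$ have nontrivial stabilizer in $C$, and $\tau Q=Q$. By Lemma \ref{base} both orbits are bases. On the first, let $\alpha$ contain one point of each $\langle\omega\rangle$-orbit and let $\beta=\emptyset$.

On the second, let $\pm v$ be the poles of $\omega$. They lie in $kQ\setminus Q$ and are swapped by $z$. Put $\beta=\{k^{-1}v\}\subseteq Q$. Let $\alpha$ contain one point of each of the six other $\langle\omega\rangle$-orbits, chosen so that $\alpha\cap Q=\tau\beta$. This is possible because no point lies in three cubes, so no $\langle\omega\rangle$-orbit is contained in $Q$. Apply Proposition \ref{regular} and Lemma \ref{extension}.
\end{proof}

\begin{prop}\label{four}
If $4\mid r$, then $\Sp$ has a Borel $r$-division by rotations.
\end{prop}

\begin{proof}
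Use amalgam (1) with $\tau=\tau_0$. Let $z=c\rho^{r/2}$ be the half-turn about $e_2$, and put
\[
E=\{\rho^j,\ \rho^jz:1\leq j<r/2\},\qquad E'=\{1,z\}.
\]
If each of $\alpha,\beta$ consists of one element of $\{1,z\}$ and one element of $\{c,zc\}$, then $(\alpha,\beta)$ is a local solution on $K$. So every pair of subsets of $C=\{1,c\}$ is a state, and the family of all local solutions is closed.

The exceptional points form three $K$-orbits: the poles $\pm e_3$, the regular $r$-gon $Ke_1$, and the $r$-gon obtained from it by a rotation through $\pi/r$. Only $\pm e_1$ have nontrivial stabilizer in $C$, and $\tau e_1=-e_1$. So all three are bases by Lemma \ref{base}. On $Ke_1$ take $\alpha=\{e_1\}$ and $\beta=\{-e_1\}$. The poles of $z$ lie in $Ke_1$, as $4\mid r$. So on the other two orbits we can take $\alpha=\emptyset$ and let $\beta$ contain one point of each $\langle z\rangle$-orbit. Apply Proposition \ref{regular} and Lemma \ref{extension}.
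\end{proof}

The last case does not need matchings.

\begin{prop}\label{two}
If $r=2m$, where $m\geq3$ is odd, then $\Sp$ has a Borel $r$-division.
\end{prop}

\begin{proof}
Let $g(x_1,x_2,x_3)=(x_3,-x_2,-x_1)$ and $\Delta=\langle\rho,g\rangle$. Write $\Delta^\pm$ for the set of elements of $\Delta$ of determinant $\pm1$. Note that $g\in\Delta^-$.

We claim that no $h\in\Delta^-$ fixes $e_3$. Put $D=\langle\rho,g^2\rangle$. Its subgroup $D_0=\langle\rho^m,g^2\rangle$ consists of diagonal matrices and is normalized by $g$. Write $h=d_0gd_1\cdots gd_n$ with $d_j\in D$ and $n$ minimal. Then $n$ is odd and $d_1,\dots,d_{n-1}\notin D_0$. If $n=1$, then $he_3$ is on the equator. Otherwise we work modulo a prime above $2$. For $d\in D\setminus D_0$, the four entries in the upper left block of $2d$ are congruent to $\zeta+\zeta^{-1}$, where $\zeta^2\neq1$ is a root of unity of odd order. This value is nonzero, and the other entries vanish. Hence $2^{n-1}d_0^{-1}he_3$ is congruent to a nonzero multiple of $(0,1,1)$. So $d_0^{-1}he_3\neq\pm e_3$, which proves the claim.

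Thus the countable set $\Omega=\Delta e_3$ is the disjoint union of $\Delta^+e_3$ and $\Delta^-e_3$. The first part contains $\pm e_3$ and the second contains $\pm e_1$. Put
\[
B=\big(\{x:x_2>0,\text{ or }x_2=0\text{ and }x_1x_3>0\}\setminus\Omega\big)\cup\Delta^-e_3.
\]
Then $B$ and $gB$ partition $\Sp$. The set $B$ avoids $\pm e_3$, and it meets every other $\langle\rho\rangle$-orbit in no points, in $m$ consecutive points, or in all $2m$ points. Let $A$ contain the first of the $m$ points in the second case, and two opposite points of the orbit in the third case, which occurs only in $\Omega$. Then $A$ is Borel, and the sets $\rho^jA$ and $g\rho^jA$ for $0\leq j<m$ partition $\Sp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{odd} and \ref{five} cover the odd values of $r\geq4$, and Propositions \ref{four} and \ref{two} cover the even ones.
\end{proof}

\begin{thebibliography}{CGM{\etalchar{+}}16}
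\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[Alo03]{alon}
N.~Alon, \emph{A simple algorithm for edge-coloring bipartite multigraphs}, Inform. Process. Lett. \textbf{85} (2003), 301--302.

\bibitem[BBW26]{bbw}
A.~Bernshteyn, M.~Bowen, and F.~Weilacher, \emph{Measurable matchings in unbalanced graphs}, preprint, arXiv:2606.11558.

\bibitem[BG08]{bg}
J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. \textbf{171} (2008), 83--121.

\bibitem[BKS22]{bks}
M.~Bowen, G.~Kun, and M.~Sabok, \emph{The uniform Gardner conjecture and rounding Borel flows}, arXiv preprint (2022).

\bibitem[CGMPT16]{cgmpt}
E.~Cs\'oka, \L.~Grabowski, A.~M\'ath\'e, O.~Pikhurko, and K.~Tyros, \emph{Borel version of the Local Lemma}, preprint, arXiv:1605.04877.

\bibitem[CGP24]{cgp}
C.~T. Conley, J.~Greb\'ik, and O.~Pikhurko, \emph{Divisibility of spheres with measurable pieces}, Enseign. Math. \textbf{70} (2024), 25--59.

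\bibitem[CL17]{cl}
E.~Cs\'oka and G.~Lippner, \emph{Invariant random perfect matchings in Cayley graphs}, Groups Geom. Dyn. \textbf{11} (2017), 211--243.

\bibitem[CMU20]{cmu}
C.~T. Conley, A.~S. Marks, and S.~T. Unger, \emph{Measurable realizations of abstract systems of congruences}, Forum Math. Sigma \textbf{8} (2020), e10.

\bibitem[GIP25]{gip}
J.~Greb\'ik, C.~Ikenmeyer, and O.~Pikhurko, \emph{Fractional divisibility of spheres with partially generic sets of rotations}, preprint, arXiv:2501.13522.

\bibitem[GMP22]{gmp}
\L.~Grabowski, A.~M\'ath\'e, and O.~Pikhurko, \emph{Measurable equidecompositions for group actions with an expansion property}, J. Eur. Math. Soc. \textbf{24} (2022), 4277--4326.

\bibitem[LN11]{ln}
R.~Lyons and F.~Nazarov, \emph{Perfect matchings as IID factors on non-amenable groups}, European J. Combin. \textbf{32} (2011), 1115--1125.

\bibitem[Mar16]{marks}
A.~S. Marks, \emph{A determinacy approach to Borel combinatorics}, J. Amer. Math. Soc. \textbf{29} (2016), 579--600.

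\bibitem[MR02]{mr}
M.~Molloy and B.~Reed, \emph{Graph colouring and the probabilistic method}, Springer, 2002.

\bibitem[MU17]{mu}
A.~S. Marks and S.~T. Unger, \emph{Borel circle squaring}, Ann. of Math. (2) \textbf{186} (2017), 581--605.

\bibitem[Myc57]{mycielski}
J.~Mycielski, \emph{On the decomposition of a segment into congruent sets and related problems}, Colloq. Math. \textbf{5} (1957), 24--27.

\bibitem[PS18]{ps}
O.~Parzanchevski and P.~Sarnak, \emph{Super-golden-gates for $PU(2)$}, Adv. Math. \textbf{327} (2018), 869--901.

\bibitem[Rob47]{robinson}
R.~M. Robinson, \emph{On the decomposition of spheres}, Fund. Math. \textbf{34} (1947), 246--260.

\bibitem[RS98]{rs}
C.~Radin and L.~Sadun, \emph{Subgroups of $\mathrm{SO}(3)$ associated with tilings}, J. Algebra \textbf{202} (1998), 611--633.

\bibitem[Slu26]{slutsky}
K.~Slutsky, \emph{The Borel Ruziewicz problem}, preprint, arXiv:2611.24066.

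\bibitem[Wag93]{wagon}
S.~Wagon, \emph{The Banach--Tarski paradox}, Cambridge University Press, 1993.

\end{thebibliography}

\end{document}
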